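\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{observation}{Observation}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{problem}{Problem}[section]

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Orb}{\mathrm{Orb}}
\newcommand{\comp}[1]{\overline{#1}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\mult}{mult}

\title{Hitting Sets for the Orbits of Read-Once Determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The orbit of a polynomial $g$ consists of the polynomials $g(Lx+c)$ with $L$ invertible. Saha and Thankey (2021) asked for efficient hitting sets for the orbits of the determinant and of iterated matrix multiplication. Both orbits are dense in the class of algebraic branching programs. We construct hitting sets of quasi-polynomial size for them.

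More generally, we give an explicit hitting set of size $n^{O(\log d)}$ for the orbits of all \emph{read-once determinants} with $n$ variables and degree at most $d$, in every characteristic. These are the polynomials $\det(A_0+x_1A_1+\dots+x_nA_n)$ for which the span of $A_1,\dots,A_n$ has an unknown basis of rank-one matrices. White-box identity tests for this class go back to Gurvits (2004). To our knowledge, a quasi-polynomial black-box test was available only when the $A_i$ themselves have rank one.

The construction uses one explicit curve. We show that a generic shift along this curve lowers the order of vanishing of any polynomial in the class by a constant factor. The proof combines a decomposition of a read-once determinant into \emph{layers} with the fact that the curve preserves a third of the rank of every symbolic matrix.
\end{abstract}

\section{Introduction}

Polynomial identity testing (PIT) is the task of deciding whether a succinctly described polynomial is zero. Evaluation at a random point solves it, and removing the randomness is a central goal of algebraic complexity. A \emph{white-box} test may inspect the description of the polynomial, whereas a \emph{black-box} test may only evaluate it. A deterministic black-box test for a class amounts to an explicit \emph{hitting set}: a set of points on which no nonzero polynomial of the class vanishes identically.

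Small hitting sets are known for sparse polynomials \cite{KS01}, read-once formulas \cite{SV15} and read-once oblivious algebraic branching programs (ROABPs) \cite{FS13,AGKS15}. They are also known for \emph{read-once determinants} (RODs), by which we mean the polynomials $\det(A_0+y_1A_1+\dots+y_nA_n)$ with $\rank A_i\le 1$ for $i\geq1$. This model expresses bipartite matching and linear matroid intersection \cite{Edm67,Lov89}. Extending work of Fenner, Gurjar and Thierauf \cite{FGT16}, Gurjar and Thierauf \cite{GT20} gave a hitting set of size $n^{O(\log n)}$ for it. All these constructions use the coordinates in which the polynomial is simple.

\medskip\noindent\textbf{Orbits.}
The \emph{orbit} of an $n$-variate polynomial $g$ is the set of all $g(Lx+c)$, where $L$ is an invertible $n\times n$ matrix and $c$ is a vector. A hitting set for an orbit has to work without knowing the good coordinates. The study of such hitting sets was initiated by Medini and Shpilka \cite{MS21} and by Saha and Thankey \cite{ST21}. Its motivation is that the closure of an orbit contains every affine projection of $g$. For example, every polynomial with a small algebraic branching program is a limit of polynomials in the orbit of a small determinant. The same holds for iterated matrix multiplication (IMM), the $(1,1)$ entry of a product of matrices of distinct variables. The following question is raised in \cite{ST21}.

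\begin{problem}\label{prob:det}
Construct efficient hitting sets for the orbits of the determinant and of IMM.
\end{problem}

\noindent\textbf{Rank-one spanned spaces.}
The determinant and IMM are both RODs \cite{Val79}, so it suffices to treat the orbits of all RODs. This class has a history of its own. Its members are the polynomials $\det(A_0+\sum_i x_iA_i)$ for which the span of $A_1,\dots,A_n$ has a basis of rank-one matrices. The basis is not given, and the $A_i$ may have any rank. Gurvits \cite{Gur04} gave a deterministic polynomial-time white-box test for rank-one spanned spaces in characteristic zero. Ivanyos, Karpinski, Qiao and Santha \cite{IKQS15} gave one that also works over finite fields.

\begin{problem}\label{prob:rod}
Construct efficient hitting sets for the orbits of all read-once determinants.
\end{problem}

We solve both problems with hitting sets of quasi-polynomial size. The size matches the bound of \cite{GT20} for RODs in known coordinates.

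\subsection{Our results}\label{sec:results}

Throughout, $n\ge2$ and $\F$ is a field containing a nonzero element $q$ of multiplicative order greater than $4n^3$. In characteristic zero we take $q=2$. In positive characteristic, a generator of any finite field with more than $4n^3+1$ elements will do, so a small field is first replaced by an extension. The letter $\K$ denotes an arbitrary extension of $\F$, and $\Orb_n(\K)$ is the union of the orbits of all $n$-variate RODs over $\K$.

\begin{definition}[The generator]\label{def:gen}
For $i\in[n]$, let
\[
p_i(s)=\prod_{j=0}^{4n-1}\bigl(s-q^{\,4n(i-1)+j}\bigr)
\qquad\text{and}\qquad
\Gamma_i(s)=\prod_{l\ne i}p_l(s).
\]
Put $\Gamma=(\Gamma_1,\dots,\Gamma_n)$ and $\G_t=z_1\Gamma(s_1)+\dots+z_t\Gamma(s_t)$, where the $z_j$ and $s_j$ are indeterminates.
\end{definition}

\begin{theorem}[Main theorem]\label{thm:main}
Let $d\ge2$ and $t=\lfloor4\log_2d\rfloor+1$. Every nonzero $f\in\Orb_n(\K)$ of degree at most $d$ satisfies $f(\G_t)\neq0$. The values of $\G_t$ on the grid $\{1,q,\dots,q^{4n^3-1}\}^{2t}$ form a hitting set of size $n^{O(\log d)}$ for these polynomials.
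\end{theorem}

\noindent\emph{Remarks.}
\begin{enumerate}
\item An ROD is multilinear, so $d=n$ is always admissible. The size of the underlying matrix plays no role. Each point of the hitting set can be computed in time polynomial in $n$.
\item For the orbit of the $r\times r$ determinant the size is $r^{O(\log r)}$. For the orbit of IMM with $d$ matrices of width $w$ it is $(wd)^{O(\log d)}$.
\item The theorem applies to every minor of $A_0+\sum_ix_iA_i$. Hence, if $A_1,\dots,A_n$ span a rank-one spanned space, some point of the hitting set for $d=n$ attains the generic rank of this matrix.
\item We do not obtain polynomial size, and we make no claim about orbit closures.
\end{enumerate}

A few more copies of the curve handle two larger classes.

\begin{theorem}[Extensions]\label{thm:ext}
Let $t=\lfloor4\log_2n\rfloor+1$ and let $f\in\K[x_1,\dots,x_n]$ be nonzero.
\begin{enumerate}
\item If $f$ lies in the orbit of a sum of two RODs, then $f(\G_{t+4})\ne0$.
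\item If $f=\det(A_0+\sum_ix_iA_i)$ and the span of $A_1,\dots,A_n$ has a rank-one spanned subspace of codimension $k$, then $f(\G_{t+k})\ne0$.
\end{enumerate}
\end{theorem}

Write $\mult_a(f)$ for the order of vanishing of $f$ at the point $a$. This quantity does not depend on the coordinates, which makes it a suitable measure of progress for orbits. Theorem~\ref{thm:main} follows by iterating the next statement.

\begin{theorem}[Multiplicity reduction]\label{thm:mult}
Let $f\in\Orb_n(\K)$ be nonzero, let $a\in\K^n$, and let $z,s$ be indeterminates over $\K$. Then
\[
\mult_{a+z\Gamma(s)}(f)\le\tfrac56\,\mult_a(f).
\]
\end{theorem}

The only property of the curve used in its proof is the following one, which makes no assumption on the ranks of the matrices.

\begin{theorem}[Rank preservation]\label{thm:rank}
Let $A_1,\dots,A_n\in\K^{m\times m'}$ with $m,m'\le n$. Then
\[
\rank_{\K(s)}\sum_i\Gamma_i(s)A_i\ \ge\ \frac13\,\rank_{\K(x)}\sum_ix_iA_i .
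\]
\end{theorem}

\subsection{Proof ideas}

\subsubsection{Proof sketch for Theorem \ref{thm:main} and Theorem \ref{thm:mult}}

The multiplicity of $f$ at the origin is at most $d$. By Theorem~\ref{thm:mult}, it is zero after $O(\log d)$ shifts. To analyse one shift, we pass to the unknown coordinates $y$ in which $f$ is an ROD and move $a$ to the origin. Let $Q$ be the lowest homogeneous part of the resulting ROD, and let $\mu$ be its degree. It is enough to bound the multiplicity of $Q$ along the curve.

\medskip\noindent\textbf{Step 1: Layers.}
Shortest-path potentials divide the variables of an ROD into layers. Each layer comes with a matrix whose rank deficiency is at least the contribution of that layer to the multiplicity (Lemma~\ref{lem:layers}).

\medskip\noindent\textbf{Step 2: Reduction to a matrix of linear forms.}
The matrix representing $Q$ may be much larger than $\mu$. We differentiate away every second layer. What remains is the determinant of an $m\times m$ matrix of linear forms with rank-one coefficients, where $m\ge\mu/2$.

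\medskip\noindent\textbf{Step 3: From rank to multiplicity.}
We apply Step 1 again, now to this small determinant at a generic point of the curve. The point depends on $s$, but the layers are merely subsets of $[n]$. They therefore define symbolic matrices whose coefficients do not involve $s$, and Theorem~\ref{thm:rank} applies to each of them. Summing over the layers bounds the multiplicity by $2m/3$. The total saving is $m/3\ge\mu/6$.

\subsubsection{Proof sketch for Theorem \ref{thm:rank}}

Let $M(s)=\sum_i\Gamma_i(s)A_i$. We first restrict $M$ to constant subspaces on both sides, so that any further restriction by $c$ dimensions lowers the rank by at most $c/3$. We then show that the restricted matrix is zero.

Let $R$ be the sum of the ranks of its coefficient matrices. A count of poles shows that its left and right kernels have polynomial bases of combined degree at most $4nR$. On the other hand, each kernel vector annihilates $A_i$ at all $4n$ roots of $p_i$. These roots form a geometric progression, and a folded Wronskian shows that \emph{each} kernel needs degree more than $2nR$, unless $R=0$.

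\subsection{Comparison with previous works}

Medini and Shpilka \cite{MS21} gave quasi-polynomial hitting sets for the orbits of read-once formulas and of sparse polynomials. Saha and Thankey \cite{ST21} treated several further models, including multilinear ROABPs of constant width. This covers IMM of constant width. Bhargava and Ghosh \cite{BG21} improved the bounds for orbits of ROABPs, with an exponent that is still polynomial in the width. Since read-once formulas and IMM of any width are RODs, Theorem~\ref{thm:main} contains both.

These works build on the generator of Shpilka and Volkovich \cite{SV15}, which is Definition~\ref{def:gen} with one root for each $p_i$. That generator fails on the orbit of the determinant. Indeed, for $n=r^2$ its coordinates span all polynomials of degree less than $r^2$. A change of basis turns its curve into the rank-one matrix $(s^{i+rj})_{0\le i,j<r}$, so a sum of fewer than $r$ copies is singular. The longer progressions of roots remove this obstruction.

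The hitting set of \cite{GT20} isolates a monomial by giving weights to the rank-one coefficients, which cannot be done when these are hidden. The algorithms of \cite{Gur04,IKQS15} need the matrices as input. For general low-degree integer circuits, Goel \cite{Goe26} derives a $2^{n^{o(1)}}$-time identity test from recently announced lower bounds for the permanent. That bound is larger than quasi-polynomial, and we do not use those lower bounds.

Our tools have the following origins. Folded Wronskians appear in the rank extractors of Forbes and Shpilka \cite{FS12} and the subspace designs of Guruswami and Kopparty \cite{GK16}. Lemma~\ref{lem:index} is a case of the index sum theorem of linear systems theory \cite{VVK79}. Passing to an extremal restriction is a semistability argument of the kind used by Faltings and W\"ustholz \cite{FW94}. The layers are a form of the dual solution for weighted matroid intersection \cite{Fra81,Sch03}. Shifting a polynomial to create low-order monomials is a technique of \cite{SV15,ASS13}.

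\subsection{Other related works}

Chatterjee, Ghosh, Gurjar, Raj and Thierauf \cite{CGGRT26} used subspace designs to place bipartite matching in NC; see also \cite{KS26}. Their criterion computes the rank of a larger matrix built from the input, and does not supply evaluation points. Bl\"aser, Jindal and Pandey \cite{BJP18} approximate the rank of a given symbolic matrix by adaptive local search. Kayal \cite{Kay12} gave a randomized test for membership in the orbit of the determinant. Sums of two RODs in known coordinates have a polynomial-time white-box test \cite{CGGR25}. The first part of Theorem~\ref{thm:ext} uses a theorem of Aravind et al.\ \cite{ACGGRS26} on principal minors of order at most four.

\section{Preliminaries}

For $S\subseteq[n]$, we write $\comp S$ for its complement, $y^S$ for $\prod_{e\in S}y_e$, and $\partial_S$ for the derivative taken once in each $y_e$ with $e\in S$. The submatrix of $G$ with rows $I$ and columns $J$ is $G[I,J]$, and $G[I]=G[I,I]$. An empty determinant equals $1$.

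\subsection{Read-once determinants and their orbits}

We write an ROD as
\[
g(y)=\det(A+UYV^T),\qquad A\in\K^{r\times r},\quad U,V\in\K^{r\times n},\quad Y=\diag(y_1,\dots,y_n).
\]
The columns of $U$ and $V$ are $u_e$ and $v_e$. The matrices $U_S$ and $V_S$ consist of the columns indexed by $S$, and $Y_S=Y[S]$. A shift of $y$ changes only $A$, so RODs are closed under shifts.

\begin{observation}\label{obs:span}
A polynomial lies in $\Orb_n(\K)$ if and only if it equals $\det(A_0+\sum_{i=1}^nx_iA_i)$ for matrices over $\K$ such that the span of $A_1,\dots,A_n$ has a basis of rank-one matrices.
\end{observation}

\begin{proof}
An invertible affine substitution does not change the span of the coefficients of the variables. Conversely, let $B_1,\dots,B_k$ be a rank-one basis. Then $\sum_ix_iA_i=\sum_e\ell_e(x)B_e$ with linearly independent forms $\ell_e$. Complete them to $n$ independent forms, and give the new forms the coefficient zero.
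\end{proof}

For $I,J\subseteq[n]$, define the bordered matrix
\[
A\langle I,J\rangle=\begin{pmatrix}A&U_J\\V_I^T&0\end{pmatrix}.
\]
Suppose that the rows of $C$ form a basis of the left kernel of $U_J$, and the columns of $D$ form a basis of the kernel of $V_I^T$. Row and column operations give
\begin{equation}\label{eq:borderrank}
\rank A\langle I,J\rangle=\rank U_J+\rank V_I+\rank(CAD).
\end{equation}
Taking a Schur complement gives, for every $S\subseteq[n]$,
\begin{equation}\label{eq:schur}
g=(-1)^{|S|}\,y^S\det\begin{pmatrix}A+U_{\comp S}Y_{\comp S}V_{\comp S}^T&U_S\\V_S^T&-Y_S^{-1}\end{pmatrix}.
\end{equation}
In particular, the coefficient of $y^S$ in $g$ is $(-1)^{|S|}\det A\langle S,S\rangle$.

\subsection{Multiplicity}

For $f\ne0$ and a point $a$ over any extension field, $\mult_a(f)$ is the least degree of a monomial of $f(a+x)$. It is zero exactly when $f(a)\ne0$, and it is preserved by invertible affine changes of coordinates.

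\begin{lemma}\label{lem:mult}
Let $f\in\K[x]$ be nonzero and $a\in\K^n$. Let $Q$ be the lowest nonzero homogeneous part of $f(a+x)$, of degree $\mu$. Let $b$ be a point over an extension of $\K$, and let $z$ be a new indeterminate.
\begin{enumerate}
\item $\mult_{a+zb}(f)\le\mult_b(Q)$.
\item If $\partial_TQ\ne0$, then $\mult_b(Q)\le|T|+\mult_b(\partial_TQ)$.
\item If $\mu\ge1$, then $\mult_{\Gamma(s)}(Q)\le\mu-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $f(a+zb+zx)\equiv z^\mu Q(b+x)\pmod{z^{\mu+1}}$. So each monomial in $x$ that occurs in $Q(b+x)$ occurs in $f(a+zb+zx)$, and hence in $f(a+zb+x)$.

(2) The operator $\partial_T$ commutes with shifts. It sends each monomial to a scalar multiple of a monomial whose degree is smaller by $|T|$.

(3) Otherwise $Q(x+\Gamma(s))=Q(x)$, and homogeneity gives $Q(x+z\Gamma(s))=Q(x)$. At a root of $p_i$, the vector $\Gamma$ is a nonzero multiple of the $i$-th unit vector. Thus $Q$ does not depend on any $x_i$, contradicting $\mu\ge1$.
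\end{proof}

\subsection{Minimal bases and folded Wronskians}

The degree of a polynomial vector is the largest degree of its entries.

\begin{lemma}[Forney \cite{For75}]\label{lem:forney}
Every subspace of $\K(s)^m$ has a basis of polynomial vectors $w_1,\dots,w_k$ with the following two properties. The $k\times k$ minors of the matrix with rows $w_1,\dots,w_k$ have greatest common divisor $1$. The largest degree of these minors is $\sum_j\deg w_j$.
\end{lemma}

Such a basis is called \emph{minimal}. We call $\sum_j\deg w_j$ its \emph{total degree}.

\begin{lemma}[Folded Wronskian; see \cite{GK16}]\label{lem:wronskian}
Let $w\in\K[s]^m$ have degree at most $4n^3$. Let $W\subseteq\K^m$ be the span of its coefficient vectors, and let $k=\dim W$. Then $w(s),w(qs),\dots,w(q^{k-1}s)$ is a basis of $W\otimes\K(s)$.
\end{lemma}

\begin{proof}
In any basis of $W$, the coordinates of $w$ are $k$ linearly independent polynomials. Choose the basis so that they are monic polynomials $g_1,\dots,g_k$ of distinct degrees $\delta_1,\dots,\delta_k$. The coefficient of $s^{\delta_1+\dots+\delta_k}$ in $\det(g_l(q^js))_{j,l}$ is the Vandermonde determinant of $q^{\delta_1},\dots,q^{\delta_k}$. These elements are distinct, so the determinant is nonzero.
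\end{proof}

\section{Rank Preservation: Proof of Theorem \ref{thm:rank}}

We begin with an upper bound on the degrees of the two kernels.

\begin{lemma}\label{lem:index}
Let $M(s)=\sum_i\Gamma_i(s)A_i$ be nonzero, and let $R=\sum_i\rank A_i$. If minimal bases of the left and right kernels of $M$ have total degrees $h$ and $h'$, then $h+h'\le4nR$.
\end{lemma}

\begin{proof}
The matrix $N=\sum_iA_i/p_i$ is a scalar multiple of $M$, so it has the same kernels. Let $\rho$ be its rank, and put $p=\prod_ip_i^{\rank A_i}$. Every minor of $\sum_ix_iA_i$ has degree at most $\rank A_i$ in $x_i$. Hence $p\det N[I,J]$ is a polynomial of degree at most $\deg p=4nR$ whenever $|I|=|J|=\rho$.

Let $\omega_I$ be the maximal minor of the left kernel basis on the coordinates outside $I$. Define $\omega'_J$ in the same way for the right kernel. Factor $N=N_1N_2$ with inner dimension $\rho$, so that each $\rho\times\rho$ minor of $N$ is a maximal minor of $N_1$ times one of $N_2$. The Pl\"ucker coordinates of a subspace are, up to signs and a common factor, the complementary coordinates of its annihilator. Therefore there is a nonzero $\phi\in\K(s)$ such that
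\[
p\det N[I,J]=\pm\,\phi\,\omega_I\,\omega'_J\qquad\text{for all $I,J$ of size $\rho$.}
\]
By Lemma~\ref{lem:forney}, the products $\omega_I\omega'_J$ have greatest common divisor $1$. So $\phi$ is a polynomial. Now choose $I$ and $J$ with $\deg\omega_I=h$ and $\deg\omega'_J=h'$, and compare degrees.
\end{proof}

Call a matrix $M$ over $\K(s)$ \emph{left stable} if $\rank(CM)\ge\rank M-c/3$ for every matrix $C$ over $\K$ whose row space has codimension $c$. For such matrices there is a lower bound.

\begin{lemma}\label{lem:lower}
Suppose that $M(s)=\sum_i\Gamma_i(s)A_i$ is nonzero, left stable, and has at most $n$ rows. With $R$ and $h$ as in Lemma~\ref{lem:index}, we have $(3n+1)R\le\frac32h$.
\end{lemma}

\begin{proof}
Let $M$ have $m$ rows and rank $\rho$. Let the row vectors $w_1,\dots,w_{m-\rho}$ be the minimal basis of its left kernel. By Lemma~\ref{lem:index}, their degrees are at most $4nR\le4n^3$. For $\ell\ge0$, let $W_\ell\subseteq\K^m$ be the span of the coefficient vectors of those $w_k$ with $\deg w_k\le\ell$. Let $c_\ell$ be its codimension.

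By stability, $M$ has rank at least $\rho-c_\ell/3$ on $W_\ell\otimes\K(s)$. This space therefore meets the left kernel in dimension at most $m-\rho-2c_\ell/3$. The intersection contains every $w_k$ of degree at most $\ell$. It follows that
\[
c_\ell\le\tfrac32\,\bigl|\{k:\deg w_k>\ell\}\bigr|,
\qquad\text{and so}\qquad
\sum_{\ell\ge0}c_\ell\le\tfrac32h .
\]
In particular, $W_\ell=\K^m$ for large $\ell$.

By Lemma~\ref{lem:wronskian}, the space $W_\ell\otimes\K(s)$ is spanned by the vectors $w_k(q^js)$ with $\deg w_k\le\ell$ and $0\le j<n$. Choose a basis from these vectors for $\ell=0$, extend it for $\ell=1$, and continue. We obtain the rows of a nonsingular $m\times m$ polynomial matrix $\Omega(s)$. At most $c_\ell$ of its rows have degree greater than $\ell$. Thus
\begin{equation}\label{eq:degree}
\deg\det\Omega\le\sum_{\ell\ge0}c_\ell\le\tfrac32h .
\end{equation}

We now count the roots of $\det\Omega$. At a root $\beta$ of $p_i$, the matrix $M(\beta)$ is a nonzero multiple of $A_i$, so $w_k(\beta)A_i=0$ for every $k$. Take $\beta=q^{4n(i-1)+j}$ with $0\le j\le3n$. Then $\beta,q\beta,\dots,q^{n-1}\beta$ are all roots of $p_i$, and hence $\Omega(\beta)A_i=0$. So $\Omega(\beta)$ has nullity at least $\rank A_i$, and $\det\Omega$ vanishes at $\beta$ to at least that order. These points are distinct for distinct pairs $(i,j)$. They account for $(3n+1)R$ roots with multiplicity, and \eqref{eq:degree} finishes the proof.
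\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Let $M=\sum_i\Gamma_i(s)A_i$. Consider matrices $C\in\K^{k\times m}$ of rank $k$ and $D\in\K^{m'\times k'}$ of rank $k'$, where $k,k'\ge0$. Choose a pair that minimizes
\[
(m-k)+(m'-k')+3\rank(CMD).
\]
The identity matrices show that the minimum is at most $3\rank M$. By minimality, both $CMD$ and its transpose are left stable.

Suppose that $R=\sum_i\rank(CA_iD)$ is positive. Then $CMD\neq0$, as one sees at the roots of the $p_i$. Applying Lemma~\ref{lem:lower} to $CMD$ and its transpose, and then Lemma~\ref{lem:index}, we get
\[
2(3n+1)R\le\tfrac32(h+h')\le6nR,
\]
which is impossible. Hence $CA_iD=0$ for every $i$. This gives
\[
\rank\sum_ix_iA_i\le(m-k)+(m'-k')\le3\rank M.\qedhere
\]
\end{proof}

\section{The Layers of a Read-Once Determinant}

Given a map $\lambda:[n]\to\Z$, we call $E_j=\lambda^{-1}(j)$ the $j$-th \emph{layer}. The unions of the layers below and above it are $E_{<j}$ and $E_{>j}$.

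\begin{lemma}[Layering lemma]\label{lem:layers}
Let $g=\det(A+UYV^T)$ be a nonzero ROD over $\K$, with $A$ of size $r\times r$. Let $Q$ be its lowest nonzero homogeneous part, and let $y^S$ be a monomial of $Q$.
\begin{enumerate}
\item There is a map $\lambda:[n]\to\Z$ such that, for every $j\in\Z$,
\[
\rank A\langle E_{<j},E_{>j}\rangle\le r-|S\cap E_j| .
\]
\item If $S\ne\emptyset$, there is a set $T\subseteq S$ such that $m=|S|-|T|$ is at least $|S|/2$ and
\[
0\ne\partial_TQ=\det(\tilde UY\tilde V^T)\qquad\text{for some }\tilde U,\tilde V\in\K^{m\times n}.
\]
\end{enumerate}
\end{lemma}

\subsection{Constructing the layers}

Let $\hat A=A\langle S,S\rangle$. It is invertible because $y^S$ occurs in $g$. Write $\mathbf 1_e$ for the unit vectors of $\K^S$, and define
\[
\begin{array}{lllll}
\hat u_e=(u_e,0),&\hat v_e=(v_e,0),&\zeta_e=y_e,&\epsilon_e=+1&\text{ if }e\notin S,\\[2pt]
\hat u_e=(0,-\mathbf 1_e),&\hat v_e=(0,\mathbf 1_e),&\zeta_e=1/y_e,&\epsilon_e=-1&\text{ if }e\in S.
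\end{array}
\]
The matrix in \eqref{eq:schur} is $\hat A+\sum_e\zeta_e\hat u_e\hat v_e^T$. Let $G$ be the $n\times n$ matrix with entries $G_{ee'}=\hat v_e^T\hat A^{-1}\hat u_{e'}$. For a nonzero constant $\gamma$, we obtain
\begin{equation}\label{eq:normal}
g=\gamma\,y^S\det\bigl(I_n+G\diag(\zeta)\bigr)=\gamma\sum_{I\subseteq[n]}\det G[I]\;y^{S\triangle I}.
\end{equation}
Put $\epsilon(I)=\sum_{e\in I}\epsilon_e$, so that $|S\triangle I|=|S|+\epsilon(I)$. Since $y^S$ has least degree, $\det G[I]=0$ whenever $\epsilon(I)<0$.

Consider the digraph on $[n]$ with an arc $e\to e'$ of length $\epsilon_e$ whenever $G_{ee'}\ne0$. Loops are allowed. A cycle with vertex set $I$ has length $\epsilon(I)$. The next argument is standard in matroid intersection; compare \cite[Chapter~41]{Sch03}.

\begin{claim}
The digraph has no cycle of negative length.
\end{claim}

\begin{proof}
Otherwise take a negative cycle $\mathcal C$ with the fewest vertices, and let $I$ be its vertex set. A cover of $I$ by two or more disjoint cycles would include a smaller negative cycle. So every cycle cover of $I$ is a single cycle.

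Suppose that a second cycle $\mathcal C'$ has vertex set $I$. An arc of $\mathcal C'$ outside $\mathcal C$, together with a path of $\mathcal C$, forms a cycle on a proper subset of $I$. Extend this to a decomposition of the multiset union of $\mathcal C$ and $\mathcal C'$ into cycles. The union has $2|I|$ arcs, so at most one cycle of the decomposition visits all of $I$. The remaining cycles have total length $\epsilon(I)$ or $2\epsilon(I)$. One of them is negative, contrary to the choice of $\mathcal C$.

Thus $I$ has exactly one cycle cover. Then $\det G[I]\ne0$, although $\epsilon(I)<0$, a contradiction.
\end{proof}

Let $\pi(e)$ be the least length of a walk ending at $e$, where the empty walk is allowed. This is an integer, and
\begin{equation}\label{eq:potential}
G_{ee'}\ne0\quad\Longrightarrow\quad\pi(e')\le\pi(e)+\epsilon_e .
\end{equation}
We view $e$ as a step from height $\pi(e)$ to height $\pi(e)+\epsilon_e$, and let $\lambda(e)$ be the lower of the two heights. That is,
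\[
\lambda(e)=\pi(e)\quad\text{for }e\notin S,\qquad\lambda(e)=\pi(e)-1\quad\text{for }e\in S.
\]

\subsection{Proof of the first part of Lemma \ref{lem:layers}}

For $\theta\in\K^n$, define $\eta\in\K^r$ and $\xi\in\K^n$ by
\[
(\eta,\xi_S)=-\hat A^{-1}\sum_e\theta_e\hat u_e,\qquad\xi_{\comp S}=\theta_{\comp S}.
\]
The definitions of $\hat A$ and $G$ give $A\eta+U\xi=0$ and
\[
\begin{array}{lll}
\xi_e=\theta_e,&v_e^T\eta=-(G\theta)_e&\text{ if }e\notin S,\\[2pt]
\xi_e=-(G\theta)_e,&v_e^T\eta=\theta_e&\text{ if }e\in S.
\end{array}
\]
In particular, the linear map $\theta\mapsto(\eta,\xi)$ is injective.

Fix $j$, and let $\theta$ be supported on the set $\{e:\pi(e)>j\}=E_{>j}\cup(S\cap E_j)$. By \eqref{eq:potential}, $(G\theta)_e=0$ whenever $\pi(e)+\epsilon_e\le j$. The displayed formulas now show that $\xi_e=0$ if $\lambda(e)\le j$, and that $v_e^T\eta=0$ if $\lambda(e)<j$. Therefore $(\eta,\xi_{E_{>j}})$ lies in the kernel of $A\langle E_{<j},E_{>j}\rangle$, and it determines $\theta$. This matrix has $r+|E_{>j}|$ columns and a kernel of dimension at least $|E_{>j}|+|S\cap E_j|$. The rank bound follows. \qed

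\subsection{Proof of the second part of Lemma \ref{lem:layers}}

Call an arc \emph{tight} if equality holds in \eqref{eq:potential}. Let $G^0$ agree with $G$ on tight arcs and be zero elsewhere. Over any cycle cover of a set $I$, the slacks in \eqref{eq:potential} add up to $\epsilon(I)$. Hence $\det G^0[I]$ equals $\det G[I]$ if $\epsilon(I)=0$, and is zero otherwise. By \eqref{eq:normal},
\[
Q=\gamma\sum_{I\subseteq[n]}\det G^0[I]\;y^{S\triangle I}.
\]

Let $E$ be the union of either the even or the odd layers, chosen so that $S_0=S\cap E$ has at least $|S|/2$ elements. Put $T=S\setminus E$ and $F=E\setminus S$. The terms that survive in $\partial_TQ$ are those with $I\cap T=\emptyset$.

Along a tight cycle, each step starts at the height where the previous step ended. So the cycle has equally many upward and downward steps in each layer. The downward steps are the elements of $S$. Consequently, a tight cycle that avoids $T$ lies inside $E$, and
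\[
\partial_TQ=\gamma\sum_{I\subseteq E}\det G^0[I]\;y^{S_0\triangle I}.
\]
A tight arc between two upward steps, or between two downward steps, joins layers of opposite parity. Thus $G^0[S_0]=0$ and $G^0[F]=0$, which gives
\[
\partial_TQ=\gamma\,y^{S_0}\det\begin{pmatrix}I_{|S_0|}&G^0[S_0,F]\,Y_F\\G^0[F,S_0]\,Y_{S_0}^{-1}&I_{|F|}\end{pmatrix}
=\gamma\det\bigl(Y_{S_0}-G^0[S_0,F]\,Y_F\,G^0[F,S_0]\bigr).
\]
The last matrix has size $m=|S_0|$ and no constant term, and each variable has a coefficient of rank at most one in it. Its determinant contains the monomial $y^{S_0}$. Absorbing $\gamma$ into one row completes the proof. \qed

\section{Reducing the Multiplicity: Proof of Theorems \ref{thm:mult} and \ref{thm:main}}

\subsection{Matrices of linear forms}

\begin{lemma}\label{lem:linear}
Let $B(y)=UYV^T$ with $U,V\in\K^{m\times n}$, and suppose that $P=\det B(y)$ is nonzero. Let $L\in\K^{n\times n}$ be invertible, and put $b=L\Gamma(s)$. Then $\mult_b(P)\le\frac23m$.
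\end{lemma}

\begin{proof}
Since $P\ne0$, we have $m\le n$. Apply the first part of Lemma~\ref{lem:layers}, over the field $\K(s)$, to the ROD
\[
P(b+y)=\det\bigl(B(b)+UYV^T\bigr).
\]
We obtain layers $E_j$ and a set $S$ with $|S|=\mult_b(P)$. Put
\[
\alpha_j=\rank U_{E_{>j}},\qquad\beta_j=\rank V_{E_{<j}},\qquad m_j=m-\alpha_j-\beta_j .
\]
Let the rows of $C_j$ be a basis of the left kernel of $U_{E_{>j}}$, and let the columns of $D_j$ be a basis of the kernel of $V_{E_{<j}}^T$. Since $U$ and $V$ have entries in $\K$, we can choose $C_j$ and $D_j$ over $\K$. The lemma and \eqref{eq:borderrank} give
\begin{equation}\label{eq:layerbound}
|S\cap E_j|\le m_j-\rank\bigl(C_jB(b)D_j\bigr).
\end{equation}

The matrix $B(Lx)$ is nonsingular over $\K(x)$, so $C_jB(Lx)D_j$ has rank at least $m_j$. The latter is a matrix of linear forms over $\K$ with at most $n$ rows and columns. Theorem~\ref{thm:rank} gives $\rank(C_jB(b)D_j)\ge m_j/3$. By \eqref{eq:layerbound}, $|S\cap E_j|\le\frac23m_j$.

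Finally, split $B(y)=\sum_ey_eu_ev_e^T$ into the terms with $\lambda(e)>j$ and those with $\lambda(e)\le j$. This shows that $m\le\alpha_j+\beta_{j+1}$, that is, $m_j\le\beta_{j+1}-\beta_j$. Summing over $j$, we get
\[
|S|\le\tfrac23\sum_j(\beta_{j+1}-\beta_j)\le\tfrac23m .\qedhere
\]
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
Write $f(a+x)=g(Lx)$, where $g$ is an ROD over $\K$ and $L$ is invertible. Let $Q$ be the lowest nonzero homogeneous part of $g$. Its degree is $\mu=\mult_a(f)$. With $b=L\Gamma(s)$, Lemma~\ref{lem:mult}(1) gives
\[
\mult_{a+z\Gamma(s)}(f)=\mult_{zb}(g)\le\mult_b(Q).
\]
This settles the case $\mu=0$. Otherwise take $T$ and $m$ from the second part of Lemma~\ref{lem:layers}. By Lemma~\ref{lem:mult}(2) and Lemma~\ref{lem:linear},
\[
\mult_b(Q)\le|T|+\mult_b(\partial_TQ)\le(\mu-m)+\tfrac23m\le\tfrac56\mu .\qedhere
\]
\end{proof}

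\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\G_0=0$, so that $\mult_{\G_0}(f)\le d$. For $j=0,\dots,t-1$, apply Theorem~\ref{thm:mult} over the field $\K(z_1,s_1,\dots,z_j,s_j)$ with $a=\G_j$. Since $(6/5)^4>2$ and $t>4\log_2d$, we obtain
\[
\mult_{\G_t}(f)\le(5/6)^t\,d<1 .
\]
Thus $f(\G_t)\ne0$. As $\deg f\le n$, the polynomial $f(\G_t)$ has degree at most $4n^2(n-1)<4n^3$ in each of its $2t$ variables. It therefore cannot vanish on a grid of side $4n^3$. The grid has $(4n^3)^{2t}=n^{O(\log d)}$ points.
\end{proof}

\section{Two Larger Classes: Proof of Theorem \ref{thm:ext}}

\subsection{Sums of two read-once determinants}

We use two known results.

\begin{lemma}[{Hartfiel and Loewy \cite[Theorem~2]{HL84}}]\label{lem:HL}
Let $N$ be a $k\times k$ matrix over a field, with $k\ge2$. Suppose that $\det(N+\diag(0,0,z_3,\dots,z_k))$ is the zero polynomial. Then $\{3,\dots,k\}$ has a partition $(X_1,X_2)$, with possibly empty parts, such that $\rank N[\{1,2\}\cup X_1,\{1,2\}\cup X_2]\le1$.
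\end{lemma}

\begin{lemma}[{Aravind et al.\ \cite[Theorem~1.3]{ACGGRS26}}]\label{lem:four}
Let $H$ be a square matrix over a field with no zero entry off the diagonal. Suppose that, for all disjoint two-element sets $I,J$ with $\det H[I,J]=0$, there is a set $X\supseteq I$ disjoint from $J$ with $\rank H[X,\comp X]=1$. If a matrix $H'$ of the same size agrees with $H$ on the principal minors of order at most $4$, then it agrees with $H$ on all principal minors.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:ext}(1)]
Write $f(x)=(g+g')(Lx)$ with RODs $g,g'$ over $\K$. If one of them is zero, Theorem~\ref{thm:main} applies. So assume that both are nonzero, and put $b=L\G_t$. By Theorem~\ref{thm:main}, no nonzero $n$-variate ROD over $\K$ vanishes at $b$.

Write $g=\det N(y)$ with $N(y)=A+UYV^T$, and let $H=V^TN(b)^{-1}U$. Then
\[
g(b+y)=g(b)\det(I_n+HY)=g(b)\sum_I\det H[I]\,y^I .
\]
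For $|I|=|J|$, the polynomial $g_{I,J}(y)=\det N(y)\langle I,J\rangle$ is an ROD over $\K$, and its value at $b$ is $\pm g(b)\det H[I,J]$. So $\det H[I,J]=0$ forces $g_{I,J}=0$. By \eqref{eq:schur}, for $X$ disjoint from $I\cup J$, the coefficient of $y^X$ in $g_{I,J}(b+y)$ is $\pm g_{I\cup X,J\cup X}(b)$. Therefore
\begin{equation}\label{eq:closed}
\det H[I,J]=0\quad\Longrightarrow\quad\det H[I\cup X,J\cup X]=0\ \text{ for all $X$ disjoint from $I\cup J$.}
\end{equation}

Take $I$, $J$ and $X$ to be distinct singletons. Then \eqref{eq:closed} shows that the digraph of nonzero off-diagonal entries of $H$ is transitive. Hence, for each strongly connected component $E$, the block $H[E]$ has no zero entry off the diagonal. Next, let $I,J\subseteq E$ be disjoint pairs with $\det H[I,J]=0$, and put $X=E\setminus(I\cup J)$. By \eqref{eq:closed}, the matrix $H[I\cup X,J\cup X]$, with $I$ and $J$ listed first, satisfies the hypothesis of Lemma~\ref{lem:HL}. It follows that $H[E]$ satisfies the hypothesis of Lemma~\ref{lem:four}.

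Define $H'$ from $g'$ in the same way, and suppose that $\mult_b(g+g')\ge5$. Then $g(b)=-g'(b)$, and $H$ and $H'$ agree on the principal minors of order at most $4$. In particular, $H_{ij}H_{ji}=H'_{ij}H'_{ji}$ for all $i,j$. By transitivity, the two digraphs have the same strongly connected components. The polynomials $\det(I_n+HY)$ and $\det(I_n+H'Y)$ factor over these components, and Lemma~\ref{lem:four} shows that the factors are equal. Thus $g+g'=0$, a contradiction.

We conclude that $\mult_{\G_t}(f)\le4$. By parts (1) and (3) of Lemma~\ref{lem:mult}, a further copy of the curve never raises the multiplicity, and lowers it if it is positive. Hence $f(\G_{t+4})\ne0$.
\end{proof}

\subsection{Spaces with a large rank-one spanned subspace}

\begin{proof}[Proof of Theorem~\ref{thm:ext}(2)]
Let $\mathcal B$ be the rank-one spanned subspace, and let $W=\{x\in\K^n:\sum_ix_iA_i\in\mathcal B\}$. Then $W$ has codimension $k$, so some $k$ unit vectors span a complement of it. The curve $\Gamma$ passes through a nonzero multiple of each unit vector. Therefore, for new indeterminates $\sigma_1,\dots,\sigma_k$, the vectors $\Gamma(\sigma_1),\dots,\Gamma(\sigma_k)$ span a complement of $W$ over $\K(\sigma)$. Let $\Pi$ be the projection onto $W$ along this complement. For further indeterminates $\tau_1,\dots,\tau_k$, put
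\[
\tilde f(x)=f\Bigl(\Pi x+\sum_{j=1}^k\tau_j\Gamma(\sigma_j)\Bigr).
\]
The linear map from $(x,\tau)$ to the argument of $f$ is surjective, so $\tilde f\ne0$. In the matrix defining $\tilde f$, the coefficients of $x_1,\dots,x_n$ span $\mathcal B$ over the extended field. By Observation~\ref{obs:span}, $\tilde f\in\Orb_n(\K(\sigma,\tau))$, and Theorem~\ref{thm:main} gives $\tilde f(\G_t)\ne0$.

The point $\Pi\G_t+\sum_j\tau_j\Gamma(\sigma_j)$ differs from $\G_t$ by a linear combination of the $\Gamma(\sigma_j)$. It is thus a specialization of $\G_{t+k}$ at which $f$ does not vanish.
\end{proof}

\end{document}
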